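\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\renewcommand{\k}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\sn}{sn}

\begin{document}
\title{Contraction of surfaces by all powers of mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed surfaces moving by a power $\a$ of the mean curvature in the three-dimensional space forms. For every $\a\ge1$, surfaces of positive scalar curvature in $\mathbb H^3$ and strictly convex surfaces in $\R^3$ and $\mathbb S^3$ contract to round points. This was known for $\a\le4$ in $\mathbb H^3$, and for $\a$ up to about $5$ in $\R^3$ and $\mathbb S^3$. The range is optimal in $\R^3$: for every $\a\in(0,1)$ there is a spheroid which does not become round.
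\end{abstract}
\maketitle

\section{Introduction}
Write $\R^3(c)$ for $\mathbb H^3$, $\R^3$ or $\mathbb S^3$ when $c=-1$, $0$ or $1$. Given a smooth immersion $X_0:M^2\to\R^3(c)$ of a closed connected surface, we study the flow
\begin{equation}\label{flow}
\partial_tX=-H^\a\nu,\qquad X(\cdot,0)=X_0 .
\end{equation}
Here $\nu$ is the outward normal of $M_t=X(M,t)$, $\k_1\le\k_2$ are its principal curvatures, and $H=(\k_1+\k_2)/2$. The factor $1/2$ only rescales time. We put $K=\k_1\k_2$.

\subsection{Background}
In Euclidean space, Huisken \cite{Hui} proved that convex hypersurfaces contract to round points when $\a=1$. Schulze proved contraction to a point for all $\a>0$ \cite{Sch05}, and roundness for $\a>1$ under an initial pinching condition \cite{Sch06}. In the appendix of \cite{Sch06}, Schulze and Schn\"urer removed this condition for surfaces when $1\le\a\le5$. They showed that the maximum of
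\begin{equation}\label{SS}
(\k_2-\k_1)H^\a/K
\end{equation}
is non-increasing. Their computation fails beyond $\a\approx5.17$; see \cite{Fra}. Large powers of the Gauss curvature are handled by entropies \cite{AGN,BCD}, and an entropy for the $\sigma_k$-flows was recently found by Luo, Wei, Zhang and Zhou \cite{LWZZ}. We know of no entropy for \eqref{flow} with $\a>1$.

In $\mathbb H^3$, Andrews and Chen \cite{AC} treated $\a=1$ for surfaces of positive scalar curvature, that is, with $K>1$. Hu, Li, Wei and Zhou \cite{HLWZ} extended this to $\a\in[1,4]$, and treated strictly convex surfaces in $\mathbb S^3$ for $\a\in[1,5]$. They also considered the speeds $K^\a$ and $(K-1)^\a$, which we do not discuss. Later work covers $K^\a$ for all $\a>1/4$ \cite{CH}, and speeds of degree one in higher dimensions \cite{LWZ}. For powers of the mean curvature, the ranges above appear to be the best known.

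\subsection{Main results}
We remove the upper bound on the power in all three spaces.

\begin{theo}\label{main}
Let $\a\ge1$. Assume that $M_0$ has positive scalar curvature if $c=-1$, and is strictly convex if $c=0,1$. Then the solution of \eqref{flow} keeps this property and contracts to a point $p$ at a finite time $T$. Let $\Theta(t)$ be the radius of the spherical solution that vanishes at time $T$. For $t$ near $T$, $M_t$ is a geodesic radial graph $u(\cdot,t)$ about $p$, and $u/\Theta\to1$ in $C^\infty(\mathbb S^2)$ as $t\to T$.
\end{theo}

In $\R^3$ no other positive power has this property.

\begin{theo}\label{sharp}
Let $0<\a<1$ and $\e>0$. There is a prolate spheroid in $\R^3$ whose evolution by \eqref{flow} satisfies $\k_1\le\e\k_2$ on the equator for all $t\in[0,T)$.
\end{theo}

\subsection{Discussion on the proof}
The case $\a=1$ is in \cite{Hui,AC,HLWZ}, so we assume $\a>1$ until \S\ref{s:sharp}.

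For large $\a$ the maximum principle still applies to \eqref{SS} at points where $\k_1/\k_2$ is small. This bounds \eqref{SS} by a multiple of $\max H^{\a-1}$, which suffices to bound the ratio of circumradius to inradius (\S\ref{s:point}). A new barrier gives a good explicit constant in this estimate (\S\ref{s:pinch}).

Roundness comes from the isoperimetric ratio, as in Gage's work on curves \cite{Gage}. For surfaces this ratio need not be monotone, even when $\a=1$ \cite{Miu}. We show that for $\a\ge5$ it decreases near the final time. If the mean width is at most $21$ times the ratio of volume to area, this follows from an inequality valid for all such convex surfaces (\S\ref{s:gage}). Otherwise it follows from the pinching estimate and the Harnack inequality (\S\ref{s:large}). The Euclidean result is uniform in the initial data, so it passes to $\mathbb H^3$ and $\mathbb S^3$ by comparison (\S\ref{s:conv}).

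\section{Evolution equations}

\subsection{Notations}
We put
\[
\b=\a-1,\quad F=H^\a,\quad D=\tfrac12(\k_2-\k_1),\quad y=D/H,\quad \cL=\partial_t-\tfrac\a2H^\b\Delta .
\]
Thus $K=H^2-D^2$ and $|A|^2=2(H^2+D^2)$. Let $\sn\varrho$ be $\sinh\varrho$, $\varrho$ or $\sin\varrho$ for $c=-1,0,1$. If $\varrho$ is the distance from a fixed point, the support function about that point is $\chi=\sn\varrho\,\langle\partial_\varrho,\nu\rangle$.

\subsection{Evolution equations}
The standard variation formulas and Simons' identity give
\begin{align}
\cL h_i^j&=\a\b H^{\b-1}\nabla_iH\nabla^jH+\tfrac\a2H^\b(|A|^2-2c)h_i^j-\b F(h^2)_i^j+(\a+1)cF\delta_i^j,\label{evh}\\
\cL F&=\tfrac\a2H^\b(|A|^2+2c)F,\qquad
\cL\chi=\tfrac\a2H^\b|A|^2\chi-(\a+1)F\sn'\varrho.\label{evF}
\end{align}

\subsection{Computation of the gradient terms}
\begin{lem}\label{grad}
Let $\psi$ be smooth. At a point where $D=\psi(H)>0$ and $\nabla(D-\psi(H))=0$, we have in a principal frame
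\[
\cL(D-\psi(H))=\tfrac\a2H^{\b-1}\big(\Gamma_1(\nabla_1H)^2+\Gamma_2(\nabla_2H)^2\big)+Q_0,
\]
where
\begin{gather*}
\Gamma_1=H\psi''-\b(1+\psi')-\frac{(1+\psi')^2}y,\qquad
\Gamma_2=H\psi''+\b(1-\psi')-\frac{(1-\psi')^2}y,\\
Q_0=\tfrac\a2H^\b(|A|^2-2c)D-2\b FHD-\tfrac12\psi'F(|A|^2+2c).
\end{gather*}
\end{lem}
\begin{proof}
By \eqref{evh}, the gradient term of $\cL H$ is $\frac\a2\b H^{\b-1}|\nabla H|^2$, and that of $\cL D$ is
\[
\tfrac\a2H^\b\Big(\frac\b H\big((\nabla_2H)^2-(\nabla_1H)^2\big)-\frac{|\nabla h_{12}|^2}D\Big).
\]
The Codazzi equations give $\nabla_1h_{12}=(1-\psi')\nabla_2H$ and $\nabla_2h_{12}=(1+\psi')\nabla_1H$. The zero order terms are read off from \eqref{evh}.
\end{proof}

\section{Contraction to a point}\label{s:point}
Along the flow $\min K$ is non-decreasing, and $T<\infty$; see \cite[Propositions 3.1 and 6.1]{HLWZ}, whose computation also applies to $c=0$. Hence the $M_t$ bound nested convex bodies $\Omega_t$, which lie in an open hemisphere if $c=1$. Let $r(t)$ and $R(t)$ be their inradius and circumradius, and let $\bar H(t)=\max_{M\times[0,t]}H$.

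We denote by $\mathcal C(C_0)$ the class of smooth closed strictly convex surfaces in $\R^3$ with
\[
r=1,\qquad R\le C_0,\qquad H\le C_0,\qquad H^{\a+1}\le C_0K .
\]
The constants in this section depend on $\a$ and $M_0$. If $M_0\in\mathcal C(C_0)$, the proofs show that they depend only on $\a$ and $C_0$.

\begin{pro}\label{rough}
On $M_t$ we have $H^{\a+1}\le C\bar H(t)^\b K$.
\end{pro}
\begin{proof}
Put $c_-=\min\{c,0\}$, $P=K+c_->0$ and $G=DF/P$. The zero order terms of $\cL\log(DF)$ and $\cL K$ are $2H^\b(H^2+\a D^2)$ and $2H^\b(H^2+\a D^2)(K+c)$. So the zero order term of $\cL G$ is non-positive.

Let $D=\psi(H)$ be a level curve of $G$, and put $\delta=P/H^2$ and $\eta=c_-/H^2$. Then $y^2=1-\delta+\eta$, and along the curve
\[
\psi'=\frac{y(2-\a\delta)}{2-\delta+2\eta},\qquad H\delta'=\delta\Big(\frac{\psi'}y+\a-2\Big),\qquad H\eta'=-2\eta .
\]
Thus $\Gamma_1,\Gamma_2$ are smooth functions of $(\delta,\eta)$ near $(0,0)$. Expanding gives
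\[
\Gamma_1(0,0)=-2\b-4,\qquad \Gamma_2(\delta,0)=-\tfrac{3\b+2}8\delta^2+O(\delta^3),\qquad \partial_\eta\Gamma_2(0,0)=1+\tfrac\b2 .
\]
Since $\eta\le0$, there is $\delta_0(\a)>0$ such that $\Gamma_1,\Gamma_2<0$ when $\delta,|\eta|\le\delta_0$.

By Lemma \ref{grad}, $e^{-t}G$ can therefore attain a new maximum only where $\delta>\delta_0$ or $|\eta|>\delta_0$. In the first case $G\le H^\b/\delta_0$. In the second case $c=-1$ and $H$ is bounded, so $G$ is bounded. Hence $G\le C\bar H^\b$. This proves the claim where $D\ge H/2$. Elsewhere $K\ge3H^2/4$.
\end{proof}

We will use the projective model of $\R^3(c)$, in which geodesics are straight lines. In this model the second fundamental form of a surface is a positive multiple of the Euclidean one. On compact sets, lengths, normal velocities and principal curvatures of convex surfaces are therefore comparable with their Euclidean values. The ratios tend to $1$ at the centre of the model.

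\begin{pro}\label{point}
We have $R\le Cr$, $\bar H\le C/r$ and $C^{-1}r^{\a+1}\le T-t\le Cr^{\a+1}$. In particular $M_t$ contracts to a point.
\end{pro}
\begin{proof}
Work first with Euclidean quantities in the projective model. Choose a unit vector $e$ orthogonal to a diameter and to a direction of least width. The projection of $\Omega_t$ along $e$ has perimeter $l\ge R$ and area $a\le CRr$. We have $\int H|\langle\nu,e\rangle|\,d\mu=l$ and $\int|\langle\nu,e\rangle|\,d\mu=2a$. H\"older's inequality, Proposition \ref{rough} and $\int K\,d\mu=4\pi$ give
\begin{equation}\label{ecc}
C^{-1}Rr^{-\a}\le\int H^{\a+1}d\mu\le C\bar H^\b .
\end{equation}

Next we use Tso's argument \cite{Tso}. Fix $t_0$ and let $r_0=r(t_0)$. Half of an inball of $\Omega_{t_0}$ stays inside $\Omega_t$ until the time $t_1=t_0+C_1^{-1}r_0^{\a+1}$. Define $\chi$ about its centre, and put $\delta=\frac12\sn(r_0/2)$ and $Z=F/(\chi-\delta)$. By \eqref{evF} and $|A|^2\ge2H^2$, at a spatial maximum of $Z$,
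\[
\partial_tZ\le Z^2\big(C-\a\delta(\delta Z)^{1/\a}\big).
\]
When $c=1$ the constant also absorbs the term $\a H^\b Z$, because $H$ is bounded below. It follows that $Z\le Cr_0^{-\a-1}$ at time $t_1$, and so $F\le CR(t_0)r_0^{-\a-1}$ there.

Every time is of the form $t_1$, apart from an initial interval on which the same inequality bounds $Z$. With $E(t)=\max_{[0,t]}R/r$ we obtain $\bar H^\a\le CEr^{-\a}$. Now \eqref{ecc} gives $E\le CE^{\b/\a}$, so $E$ is bounded.

If $r$ stayed away from zero, Proposition \ref{rough} would bound both principal curvatures above and below. The flow would then extend past $T$, by the estimates of \cite{And04} and Schauder theory. So $r\to0$, and comparison with spheres gives the bounds for $T-t$.
\end{proof}

\section{Curvature pinching in $\R^3$}\label{s:pinch}
In this section $c=0$ and $\a\ge5$. On a given surface we put
\[
H_0=\max H,\quad \vp=H^\b,\quad \vp_0=H_0^\b,\quad L=-\log y\in(0,\infty],\quad L_*=\frac4{2\b-3},\quad k^2=\frac{4\b}{\b+3}.
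\]
We will prove the two scale invariant inequalities
\begin{align}
L&\ge L_*\vp/\vp_0,\label{P}\\
\Delta\vp&\ge-k^2H_0^2\vp_0.\label{S}
\end{align}

\begin{lem}\label{conseq}
If \eqref{P} holds, then for some $k_1=k_1(\a)<k$,
\[
\k_2\le\frac{2(\b-1)}\b H_0,\qquad \frac\b\a|A|^2\le k_1^2H_0^2,\qquad K\ge\frac{2H^2\vp}{\vp_0/L_*+\frac{19}{15}\vp}.
\]
\end{lem}
\begin{proof}
We have $\k_2=2H/(1+\tanh\frac L2)$, $|A|^2=4H^2/(1+\tanh L)$ and $K=2H^2/(1+\coth L)$. The inequality $\coth x\le1/x+x/3$ and $L_*\le4/5$ give the last claim. They also give $\tanh\frac{L_*}2>\frac1{\b-1}$ and $\tanh L_*>\frac2{\b+1}$. For $\tau=\vp/\vp_0\in[0,1]$, concavity now shows that
\[
\tfrac\b{\b-1}\tau^{1/\b}\le1+\tfrac\tau{\b-1}\le1+\tanh\tfrac{L_*\tau}2,\qquad
\tfrac{\b+3}{\b+1}\tau^{2/\b}<1+\tfrac{2\tau}{\b+1}+\tau\big(\tanh L_*-\tfrac2{\b+1}\big)\le1+\tanh(L_*\tau).
\]
These are the first two claims.
\end{proof}

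\begin{pro}\label{pinch}
There is $\vartheta_0(\a,C_0)>0$ such that, if $M_0\in\mathcal C(C_0)$, then \eqref{P} and \eqref{S} hold on $M_t$ whenever $r(t)\le\vartheta_0$.
\end{pro}
\begin{proof}
Let $j(L)=\frac34L^2+\frac14L^3$ and $N(L)=\b L-j(L)$. Let $\Lambda(z)$ solve $\Lambda'=N(\Lambda)$ with $\Lambda(0)=L_*$. It is increasing, and $L_*e^{\b z}\le\Lambda\le Ce^{\b z}$ for $z\le0$.

For $b>0$ we use the barrier $\psi(H)=H\exp(-\Lambda(\log(H/b)))$. Where $D=\psi(H)$ we have $L=\Lambda$ and $\psi'=y(1-N)$. With $E=e^L-1$ and $B=1+2E-j'$, Lemma \ref{grad} gives
\begin{gather*}
\Gamma_2=-y\big(\b(BL-E)+E^2-Bj\big),\qquad \Gamma_1=\Gamma_2-2\b+4(N-1),\\
Q_0=H^{\a+2}y(1+y^2)(N-\b\tanh L).
\end{gather*}
We claim that all three are negative for $0<L\le L_*$. In this range $L\le\frac45$ and $\b L\le2+\frac32L$.

First, $BL-E=L^3/12+\sum_{n\ge4}(2n-1)L^n/n!>0$. Also $B\le1+L$ by convexity, $j<L^2$, and $E^2\ge L^2(1+L)$. So $\Gamma_2<0$. Next, $N\le2+\frac32L-\frac34L^2\le\frac{11}4$, so $\Gamma_1<0$. Finally, $\tanh L\ge3L/(3+L^2)$ gives
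\[
\b(L-\tanh L)\le\frac{(2+\frac32L)L^2}{3+L^2}<j,
\]
because $1-3L+3L^2+L^3>0$. So $Q_0<0$.

By continuity these signs persist for $z\le z_0$, with some $z_0(\a)>0$. Initially $L\ge\vp/(2C_0)$, so $D<\psi(H)$ on $M_0$ for all $b\ge b_0(\a,C_0)$. The maximum principle gives
\begin{equation}\label{barrier}
L\ge\Lambda(\log(H/b))\quad\text{on }M_t,\qquad b=\max\{b_0,e^{-z_0}\bar H(t)\}.
\end{equation}

Andrews' Harnack inequality \cite{And94} (see also \cite[Theorem 13]{AMZ}) states that
\begin{equation}\label{harnack}
\partial_tF-h^{-1}(\nabla F,\nabla F)+\frac{\a F}{(\a+1)t}\ge0 .
\end{equation}
In particular $t^{1/(\a+1)}H_0(t)$ is non-decreasing. We also have $H_0\ge1/R$. With Proposition \ref{point}, it follows that $H_0\to\infty$ and $\bar H/H_0\to1$ as $r\to0$, uniformly over $\mathcal C(C_0)$. So $b\le H_0$ in \eqref{barrier} when $r$ is small, and \eqref{P} follows.

Since $h^{-1}\ge g^{-1}/(2H)$, \eqref{harnack} and \eqref{evF} give
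\[
\Delta F+|A|^2F\ge\frac{|\nabla F|^2}{\a F}-\frac{2H}{(\a+1)t},
\qquad\text{hence}\qquad \Delta\vp\ge-\frac\b\a|A|^2\vp-\frac Ct .
\]
Lemma \ref{conseq} now gives \eqref{S} once $H_0$ is large.
\end{proof}

\section{An inequality of Gage type}\label{s:gage}
In this section and the next, $\Sigma\subset\R^3$ is a smooth closed strictly convex surface. Its support function is $s$ and its enclosed volume is $V$. We write
\[
[\phi]=\frac1{4\pi}\int_\Sigma\phi\,d\mu,\qquad w=[H],\qquad I=\frac{|\Sigma|^3}{36\pi V^2}\ge1 .
\]
So $w$ is half the mean width, and $[K\phi]$ is the mean of $\phi$ over the Gauss sphere. The next lemma is an averaged form of Blaschke's rolling theorem.

\begin{lem}\label{kernel}
Put the origin at the Steiner point. For every unit vector $e$,
\[
[(1+\langle\nu,e\rangle)\k_1]\le s(e)\le2w-[(1+\langle\nu,e\rangle)\k_1].
\]
In particular $|s-w|\le2[D]$.
\end{lem}
\begin{proof}
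Let $\theta$ be the angle between $\nu$ and $e$. Two integrations by parts along a meridian of $\mathbb S^2$ give
\[
\tfrac12\int_0^\pi(s_{\theta\theta}+s)(1+\cos\theta)\sin\theta\,d\theta=s(e)-\tfrac32\int_0^\pi s\cos\theta\sin\theta\,d\theta .
\]
The last term averages to zero over the meridians, by the choice of origin. Now use $1/\k_2\le s_{\theta\theta}+s\le1/\k_1$, $\k_2=2H-\k_1$ and $[H\nu]=0$.
\end{proof}

From now on we scale $\Sigma$ so that $|\Sigma|=3V$. For any origin, the Minkowski formulas give
\begin{equation}\label{mink}
[1]=[s]=[Hs]=I,\qquad [Ks]=w,\qquad [K]=1 .
\end{equation}
Also $w^2\ge I\ge1$ and $\max H\ge1$. If $s\ge\rho$ for some $\rho<1$, we will use the weight $s-\rho$, for which
\begin{equation}\label{mom}
\Big[(s-\rho)\Big(H-\frac1{1-\rho}\Big)\Big]=-\rho w,\qquad [(s-\rho)K]=w-\rho .
\end{equation}

\begin{pro}\label{gage}
There is an absolute constant $\gamma>0$ such that, if $|\Sigma|=3V$ and $w\le7/2$, then
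\[
[H^5(H-1)]\ge\gamma\min\{I-1,1\}.
\]
\end{pro}
\begin{proof}
Let $f=H^5(H-1)$. We may assume that $[f]\le10^{-3}$.

\emph{Step 1. A lower bound for $s$.} Let $\ell=0.08192$. Then
\[
f+\ell H=H(H-0.8)^2\big(2H^2+(H-0.8)^2(H+0.2)\big)\ge2H^3(H-0.8)^2 .
\]
For $H\ge0.9$ we have $H^{3/2}(H-0.8)\ge(1.5H-0.5)(H-0.8)\ge\sqrt{2.5}\,(H-0.9)$. In general $K-2a\k_1\le(H-a)_+^2$. Therefore
\begin{equation}\label{low}
f+\ell H\ge0,\qquad f+\ell H\ge K-1.6\k_1,\qquad f+\ell H\ge5(K-1.8\k_1).
\end{equation}
Let $\rho_*=[\k_1]$, $z=[\k_1\nu]$ and $\rho_S=\rho_*-|z|$. Multiply the last inequality by $1+\langle\nu,e\rangle\in[0,2]$ and integrate. This gives $9\rho_S\ge5-2\ell w-2[f]$. Hence $\rho_S\ge0.49$, and $\rho_S\ge0.53$ if $w\le1.3$. By Lemma \ref{kernel}, $\rho_S\le s\le2w-\rho_S$ about the Steiner point.

\emph{Step 2. The case $w\le1.3$.} Take the Steiner point as origin, so that $0.53\le s\le2.07$. Put $h=H-1$ and $u=s-1$. Then $[hu]=I-w$ and $[2H-1-K]=2w-I-1$.

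The number $I$ is the mean of $s^2-\frac12|\nabla s|^2$ over $\mathbb S^2$, and $s$ has no spherical harmonics of degree one. So $[K(s-w)^2]\le(w^2-I)/2$. Since $(w-1)(1.3-w)\ge0$, this implies
\[
[Ku^2]\le0.95[2H-1-K]+0.45[hu].
\]
With \eqref{mink} we obtain $[f]\ge[P]$, where
\[
P=f-hs+0.53(Hs+h-Ks)+0.24\big(Ku^2-0.95(2H-1-K)-0.45hu\big).
\]
We claim that $P\ge\gamma(H^2-K+u^2)$. Since $P$ is affine in $K$, it suffices to check $K=0$ and $K=H^2$.

For $K=0$,
\[
P=f-0.12434H+0.17724+(s-0.53)(0.53-0.578h).
\]
The tangent line of $f$ at $H=0.87$ lies below $f$ on $[0,\infty)$, and gives $f\ge0.126H-0.1745$. So $P\ge0.002$ for $H\le1.9$. For $H\ge1.9$ we have $P\ge H^2$.

For $K=H^2$,
\[
P=(0.698+H+H^2+H^3+H^4)h^2-(1.108+0.53H)hu+0.24H^2u^2 .
\]
At $H=0.86$ the square of the middle coefficient is less than $2.446$, and four times the product of the other two exceeds $2.471$. The ratio of these two quantities decreases with $H$. So $P\ge\gamma u^2$ for $H\ge0.86$. For $H\le0.86$, $P$ is increasing in $u\ge-0.47$. At $u=-0.47$ it exceeds its value for $K=0$ by $0.000116H^2$, so $P\ge0.002$.

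This proves the claim. The proposition follows in this case, since
\[
I-1=[H^2-K-h^2+2hu]\le[H^2-K+u^2].
\]

\emph{Step 3. The case $1.3\le w\le3.5$.} We derive a contradiction. Move the origin from the Steiner point by $\tau z$, where $0\le\tau\le1$. By Lemma \ref{kernel}, $s$ then lies in an interval of length $2(w-\rho_S)$ with left endpoint $\rho_*-(1-\tau)|z|$. So for each $\rho\in[0.49,\rho_*]$ there is an origin for which
\[
m=\frac{s-\rho}{2w-0.98}\in[0,1].
\]

The tangent lines of $H^4(H-1)$ at $1.2$ and at $1.17$ give $f+\ell H\ge A_1H^2-A_2H$, with $(A_1,A_2)$ as in the table.
\[
\begin{array}{cccccc|c|c}
\lambda&\rho&A_1&A_2&b_1&b_2&\text{the two sides of \eqref{disc}}&\min\Psi>\\\hline
1&0.49&3.456&3.651&1.1&1.11&9.929<9.979&-0.046\\
1&0.59&3.456&3.651&0.82&1.25&8.243<8.275&0.036\\
0&0.645&2.962&3.067&0.78&1.275&14.800<14.826&0.005
\end{array}
\]
Each row satisfies
\begin{equation}\label{disc}
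(A_2+b_1-1.6\lambda)^2<4(A_1-\lambda-b_2)\Big(\frac{b_1}{1-\rho}-\frac{0.64\lambda}{\lambda+b_2}\Big).
\end{equation}
We claim that
\[
f+\ell H\ge\lambda(K-1.6\k_1)+m\Big(b_1\Big(H-\frac1{1-\rho}\Big)+b_2K\Big).
\]
For $m=0$ this is \eqref{low}. For $m=1$, write $K=H^2-D^2$ and $\k_1=H-D$, maximize over $D$, and use \eqref{disc}. The claim follows, as both sides are affine in $m$.

If $\rho\le\rho_*$, we integrate and use \eqref{mom} to get
\[
[f]\ge\lambda(1-1.6\rho_*)+\Psi(w),\qquad \Psi(w)=\frac{b_2(w-\rho)-b_1\rho w}{2w-0.98}-\ell w .
\]
The function $\Psi$ is concave, so the last column follows by evaluating it at $1.3$ and $3.5$. The first row gives $\rho_*>0.59$. The second row then gives $\rho_*>0.645$. The third gives $[f]>0.005$, a contradiction.
\end{proof}

\section{Surfaces of large mean width}\label{s:large}
We use the notation of \S\S\ref{s:pinch}--\ref{s:gage}.

\begin{pro}\label{large}
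Let $\a\ge5$, $|\Sigma|=3V$ and $w\ge7/2$. If $\Sigma$ satisfies \eqref{P} and \eqref{S}, then
\[
\int_\Sigma H^\a(H-1)\,d\mu\ge\frac1{100}.
\]
\end{pro}

Put $\xi=1-1/H$, so that the integrand is $H^2\vp\xi$. Also put
\[
\rho=\frac\b{2(\b-1)H_0}\le\frac23,\qquad \e=\frac35\rho^2,\qquad \omega=\frac12+\frac7{2\b}.
\]

\subsection{Three estimates}
The first estimate shows that $H$ is large on a set of definite size.

\begin{lem}\label{bump}
Let $\Phi\ge0$ be a convex function of $\vp\ge0$ which vanishes near $0$, and write $\Phi=H^2\Psi(\vp)$. Then
\[
\int_\Sigma\Phi\,d\mu\ge\frac{\pi(\b+3)}\b\int_0^1\tau^\omega\,\Psi(\vp_0\tau)\,d\tau .
\]
\end{lem}
\begin{proof}
We may scale so that $H_0=1$. Then $0<K\le1$, so the injectivity radius is at least $\pi$. Let $B_r$ be the geodesic disc about a maximum point of $\vp$, and let $v(r)=\int_{\partial B_r}(\vp-a)_+$ with $0<a<1$.

By \eqref{S}, $\Delta(\vp-a)_+\ge-k^2$ in the sense of distributions. Comparison gives $|B_r|\le\pi r^2$ and $\Delta r\ge\cot r$. Hence $v'\ge v\cot r-k^2\pi r^2$. Since $r\le2\tan(r/2)$, integration gives
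\[
v(r)\ge2\pi\sin r\,\big(1-a-k^2\tan^2(r/2)\big)_+ .
\]
Integrate in $r$, substitute $\tau=1-k^2\tan^2(r/2)$, and superpose in $a$. We obtain
\[
\int_\Sigma\Phi\,d\mu\ge\int_0^1\frac{4\pi k^2\,\Phi(\tau)}{(k^2+1-\tau)^2}\,d\tau\ge\frac{4\pi}{k^2}\int_0^1\tau^{2/k^2}\Phi(\tau)\,d\tau .
\]
Finally, $2/k^2+2/\b=\omega$.
\end{proof}

By Lemma \ref{conseq}, the radii of curvature of $\Sigma$ are at least $\rho$. So $s-\rho$ is the support function of a convex body. Let $R'>0$ be its circumradius, take its circumcentre as origin, and put $m=(s-\rho)/R'\in[0,1]$.

\begin{lem}\label{weight}
For $0\le a\le1$ we have $\int_{\{m\le a\}}K\,d\mu\le4\pi a$. For $d\le\e$,
\[
\int_\Sigma mH^2(\xi-d)\,d\mu\ge2\pi(\e-d).
\]
\end{lem}
\begin{proof}
The first part is Linhart's argument \cite{Lin}. There are finitely many unit vectors $e_i$ with $m\ge\max_i\langle e_i,\nu\rangle\ge0$. The Voronoi cell of $e_i$ in $\mathbb S^2$ is star-shaped about $e_i$ and lies in the hemisphere centred at $e_i$. So the set where $\langle e_i,\nu\rangle\le a$ occupies at most the fraction $a$ of this cell.

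It follows that $\int mK\,d\mu\ge2\pi$. Let $P_i=\int mH^id\mu$. Then $P_2\ge\int mK\,d\mu\ge2\pi$. By \eqref{mom} and $w\ge7/2$,
\[
\frac{P_0}{1-\rho}-P_1\le bP_2,\qquad b=\rho+\frac{\rho^2}{3.5-\rho}.
\]
Put $q=P_1/P_2$. Since $P_0\ge q^2P_2$, we get $q^2\le(1-\rho)(q+b)$. On the other hand,
\[
\frac{(1-\e)^2-(1-\rho)(1-\e+b)}{\rho^2}=0.4-0.6\rho+0.36\rho^2-\frac{1-\rho}{3.5-\rho}\ge0.114-0.396\rho+0.36\rho^2>0 .
\]
So $q\le1-\e$. The integral in the lemma equals $(1-d-q)P_2$.
\end{proof}

The third estimate controls the region where $H<1$. Put
\begin{gather*}
Q=\frac{\vp_0}{L_*}+\frac{19}{15},\qquad n=\b-\frac54,\qquad \b'=\sqrt{n(\b-\tfrac12)},\\
E(a)=\int_0^\infty\frac{e^{-\tau}\,d\tau}{\sqrt{\tau+a}}\le\frac2{\sqrt a+\sqrt{a+4/\pi}} .
\end{gather*}
The last inequality is \cite[7.1.13]{AS}.

\begin{lem}\label{basic}
Let $\theta\ge1$ and $0\le d\le\e$ be such that $\vp\xi\ge\theta(\xi-d)$ for all $H\ge1$. Let $\Phi$ be as in Lemma \ref{bump}, with $\Phi=0$ for $\vp\le\theta$ and
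\begin{equation}\label{exc}
\Phi\le H^2\big((\vp-\theta)\xi+\theta\min\{\xi,d\}\big)\quad\text{for }\vp\ge\theta .
\end{equation}
Then $\int H^\a(H-1)\,d\mu\ge T_1+T_2-T_3$, where
\[
T_1=2\pi\theta(\e-d),\qquad T_2=\int_\Sigma\Phi\,d\mu,\qquad
T_3=\frac\pi{\sqrt{2e}}\,\frac Q{\theta\b'}\min\Big\{\sqrt\pi,\frac{E(nd)}{\sqrt{1-d/2}}\Big\}.
\]
\end{lem}
\begin{proof}
Where $H\ge1$ we have $H^2\vp\xi\ge m\theta H^2(\xi-d)+\Phi$.

Where $H<1$, put $u=-\xi>0$, so that $\vp=(1+u)^{-\b}$. Define
\[
J(x)=\sup_{u>x}\frac{(1+u)^{-\b}(u-x)}{\theta(u+d)},\qquad x(m)=\inf\{x>0:J(x)\le m\}.
\]
Lemma \ref{conseq} gives $QK\ge2H^2\vp$ in this region. Hence
\[
H^2\vp\xi+\tfrac12Q\,x(m)K\ge m\theta H^2(\xi-d).
\]
By Lemma \ref{weight}, $\int x(m)K\,d\mu\le4\pi\int_0^\infty J\,dx$, and the terms containing $m\theta$ integrate to at least $T_1$. It remains to show that $2\pi Q\int_0^\infty J\,dx\le T_3$.

Write $u=x+(1+x)v$. We have $u+d\ge2\sqrt{(1+x)v(x+d)}$ and $\sqrt v\,(1+v)^{-\b}\le(e(2\b-1))^{-1/2}$. Therefore
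\[
J(x)\le\frac{(1+x)^{1/2-\b}(x+d)^{-1/2}}{2\theta\sqrt{e(2\b-1)}}.
\]
Now substitute $1+x=e^\tau$, and use $x+d\ge e^{\tau/2}\max\{\tau,(1-d/2)(\tau+d)\}$.
\end{proof}

\subsection{Proof of Proposition \ref{large} when $\e\ge1/20$}
Take $d=1/20$ and $\theta=3(\b+3)/8$, and put $x_0=\vp_0/\theta$. For $H\ge1$ we have $\vp\ge e^{\b\xi}\ge e^{2/3}(\frac13+\b\xi)$. So the condition $\vp\xi\ge\theta(\xi-d)$ follows from the discriminant inequality $(\theta-0.649)^2\le0.389\b\theta$, which holds for $\b\ge4$.

\emph{The term $T_1$.} By convexity,
\[
H_0^{-2}=\vp_0^{-2/\b}\ge\frac49\Big(1+\frac2\b-\frac{2\vp_0}{\b\,1.5^\b}\Big).
\]
The function $\b\theta/1.5^\b$ is decreasing for $\b\ge4$ and less than $2.08$. Hence
\[
T_1\ge\frac{3\pi}4(\b+3)\Big(\frac{\b^2+2\b-4.16x_0}{15(\b-1)^2}-\frac1{20}\Big).
\]
At $x_0=4/3$ the right side is at least $\frac\pi{80}\big(20+(\b-1)+\frac{40.2}{\b-1}\big)>1.283$. Thus
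\begin{equation}\label{T1}
T_1\ge1.283-S\,(x_0-\tfrac43),\qquad S=\frac{3\pi}4\cdot\frac{4.16(\b+3)}{15(\b-1)^2}\le\frac{0.654(\b+3)}{(\b-1)^2}.
\end{equation}

\emph{The term $T_3$.} The ratio $(\b-\frac32)/\b'$ increases to $1$. At $\b=5,6,8$ it is at most $0.8521$, $0.8805$, $0.9136$. The function $E(n/20)$ decreases, and at $\b=4,5,6,8$ it is at most $1.2833$, $1.2184$, $1.1652$, $1.0811$. So their product is at most $1.094$ on each of $[4,5]$, $[5,6]$, $[6,8]$ and $[8,\infty)$. Since $1/L_*=(\b-\frac32)/2$, we obtain
\begin{equation}\label{T3}
T_3\le0.747x_0+0.273 .
\end{equation}

\emph{The term $T_2$.} Let $\sigma=1.5$ for $\b<8$ and $\sigma=1.95$ for $\b\ge8$. We take $\Phi=\frac\sigma\b H^2(\vp-\theta)_+$, which is convex in $\vp$.

To check \eqref{exc}, write $\vp=\theta v^4$ with $v\ge1$. Then $\b\xi\ge4(1-\vp^{-1/4})$, and so $\sigma-\b\xi\le(4-\sigma)(v_1-v)/v$. Here $v_1=1.258$ for $\b<8$, and $v_1=1.37$ for $\b\ge8$. It follows that
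\[
(v^4-1)(\sigma-\b\xi)\le(4-\sigma)\frac{(v_1-1)^2}4\cdot\frac{(v_1+1)(v_1^2+1)}{v_1}.
\]
The right side is less than $0.2$ in the first case and less than $0.4$ in the second. In both cases it is less than $\b\min\{\xi,d\}$. This proves \eqref{exc}.

Apply Lemma \ref{bump}, keeping only $\tau\ge1/2$. We have $\int_{1/2}^1\tau^\omega d\tau\le\frac43\int_{1/2}^1\tau^{\omega+1}d\tau$. From $\tau^a\ge1-a(1-\tau)/\tau$ we get $\int_{1/2}^1\tau^{\omega+1}d\tau\ge0.329(1-1.09/\b)$. Therefore
\[
T_2\ge\frac{3\pi}8\Big(1+\frac3\b\Big)^2\sigma\int_{1/2}^1\tau^\omega(x_0\tau-1)_+d\tau\ge0.387\sigma\Big(1+\frac{4.9}\b\Big)\big(x_0-\tfrac43\big)_+ .
\]
The coefficient $0.387\sigma(1+4.9/\b)$ is at least $0.747+S$. Indeed, $S$ is a convex function of $1/\b$, so it suffices to check the endpoints of $[\frac18,\frac14]$ and of $[0,\frac18]$.

Adding \eqref{T1} and \eqref{T3}, we conclude that
\[
T_1+T_2-T_3\ge1.283-\tfrac43\cdot0.747-0.273>0.01 .
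\]

\subsection{Proof of Proposition \ref{large} when $\e<1/20$}
Now $H_0>\sqrt3\,\b/(\b-1)$, and so $\vp_0\ge3^{\b/2}e$. Take
\[
d=\frac1{\b H_0^2}\le\e,\qquad \theta=1+\frac2{H_0}+\frac2{H_0^2}<2.83,\qquad \Phi=H^2\xi\,(\vp-\theta)_+ .
\]
The condition $\vp\xi\ge\theta(\xi-d)$ holds because $\vp\ge1+\b\xi$ and $(\theta-1)^2\le4\b\theta d$. The function $\Phi=(\vp^{2/\b}-\vp^{1/\b})(\vp-\theta)_+$ is convex and satisfies \eqref{exc}. We have $T_1\ge0$ and $\theta T_3\le1.195\vp_0+0.98$.

For $H\le H_0$,
\[
\xi(\vp-\theta)_+\ge\vp\xi-\theta(1-1/H_0)\ge\vp\xi-1.28 .
\]
So Lemma \ref{bump} gives
\[
T_2\ge\frac{2\pi}5\,\frac{\b+3}{\b+1.4}\Big(1-\frac{1.08}{H_0}\Big)\vp_0-2.97 .
\]
Since $H_0>\sqrt3$, we have $\theta(1-1.08/H_0)\ge1$. Hence
\[
\theta(T_2-T_3)\ge\Big(0.06+\frac2{\b+1.4}\Big)3^{\b/2}e-2.97\cdot2.83-0.98>1 .
\]
This completes the proof of Proposition \ref{large}.\qed

\section{Convergence}\label{s:conv}

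\subsection{Uniform convergence in $\R^3$}
\begin{pro}\label{unif}
Let $\a>1$ and $\e>0$. There is $\vartheta(\a,C_0,\e)\in(0,1)$ such that every solution with $M_0\in\mathcal C(C_0)$ satisfies $R(t)\le(1+\e)r(t)$ whenever $r(t)\le\vartheta$.
\end{pro}
\begin{proof}
If $\a\le5$, the maximum of \eqref{SS} is non-increasing \cite[Lemma A.2]{Sch06}. So $\int D^{\a+1}d\mu\le\int DF\,d\mu\le4\pi C_0$. By H\"older's inequality and Proposition \ref{point}, $\int D\,d\mu\le Cr^{1+\b/(\a+1)}$. Lemma \ref{kernel} gives the claim.

Let $\a>5$, and put $\lambda=|M_t|/(3V)\ge1/(3r)$. The isoperimetric ratio satisfies
\[
\frac d{dt}\log I=-\frac6{|M_t|}\int_{M_t}H^\a(H-\lambda)\,d\mu ,
\]
and $I\le C$ by Proposition \ref{point}. Suppose $r(t)\le\vartheta_0$, so that Proposition \ref{pinch} applies. Note that $H^\a(H-1)\ge H^5(H-1)$ for all $H\ge0$. So Proposition \ref{gage} or Proposition \ref{large}, applied to the dilated surface $\lambda M_t$, gives
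\[
\frac d{dt}(I-1)\le-\frac{I-1}{Cr^{\a+1}}\le-\frac{I-1}{C'(T-t)}.
\]
Hence $I\to1$ as $r\to0$, uniformly over $\mathcal C(C_0)$. Since $R\le Cr$, the claim follows from Blaschke's selection theorem and the equality case of the isoperimetric inequality.
\end{proof}

\subsection{Convergence of the rescaled solution}
\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{point}, $M_t$ contracts to a point $p$. We first show that $R/r\to1$.

Use the projective model centred at $p$, with Euclidean radii. By Propositions \ref{rough} and \ref{point}, the dilated surfaces $r(t)^{-1}M_t$ belong to one class $\mathcal C(C_0)$ for $t$ near $T$. Fix $\e>0$ and take $\vartheta$ from Proposition \ref{unif}.

Given $t$ near $T$, choose $t_0<t$ with $r(t)=\vartheta r(t_0)$. Rescale space and time so that $r(t_0)=1$, $t_0=0$ and $t\le C$. On $[0,t]$, the Euclidean normal speed of our surfaces lies between $1-\delta$ and $1+\delta$ times the Euclidean $H^\a$. Here $\delta\to0$ as the original time tends to $T$. Let $\Omega'_\tau$ be the Euclidean solution that starts from $\Omega_{t_0}$. The comparison principle gives
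\[
\Omega'_{(1+\delta)t}\subset\Omega_t\subset\Omega'_{(1-\delta)t}.
\]
The larger body has inradius at least $\vartheta$. So for small $\delta$, Proposition \ref{point} shows that the smaller body exists and is within distance $C\delta\vartheta^{-\a}$ of the larger. The smaller body has inradius at most $\vartheta$, so Proposition \ref{unif} applies to it. Hence $\limsup R/r\le1+\e$, and so $R/r\to1$.

Thus $M_t$ lies between concentric geodesic spheres whose radii have ratio tending to $1$. Comparison with these spheres shows that their centre is within $o(r)$ of $p$, and that $r/\Theta\to1$. So $u/\Theta\to1$ uniformly.

Next we bound the speed from below, by an argument that goes back to Smoczyk; see \cite{AMZ}. Let $t_1$ be near $T$, and choose $t_0$ with $\Theta(t_0)=2\Theta(t_1)$. Given $x\in M_{t_1}$, let $q=\exp_x(\frac12\Theta(t_1)\nu)\in\Omega_{t_0}$, and define $\chi$ about $q$. The function
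\[
Y=\chi+2(\a+1)(t-t_0)F
\]
is positive at time $t_0$. On $[t_0,t_1]$ we have $(t-t_0)H^\b\le C\Theta(t_0)^2$, and $\sn'\varrho$ is close to $1$. So \eqref{evF} gives $\cL Y\ge\frac\a2H^\b|A|^2Y$, and $Y$ stays positive. At $(x,t_1)$ we have $\chi=-\sn(\frac12\Theta(t_1))$. Hence $F\ge C^{-1}\Theta^{-\a}$ there.

Propositions \ref{rough} and \ref{point} now give $C^{-1}\le\Theta\k_i\le C$. The rescaled equation is therefore uniformly parabolic. The H\"older estimate for second derivatives in two space variables \cite{And04} and Schauder theory bound all derivatives of $u/\Theta$. By interpolation, $u/\Theta\to1$ in $C^\infty$.
\end{proof}

\section{Powers less than one}\label{s:sharp}
\begin{proof}[Proof of Theorem \ref{sharp}]
By \cite{Sch05}, a spheroid remains a smooth strictly convex surface of revolution until it shrinks to a point. Parametrize it by the latitude $\phi$ of its normal. Let $r_1$ be the radius of curvature of the meridian, let $r_2$ be the other principal radius, and put $x=r_2/r_1$. We have
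\[
\partial_\phi r_2=(r_2-r_1)\tan\phi,\qquad \partial_tr_1=-F_{\phi\phi}-F,\qquad \partial_tr_2=F_\phi\tan\phi-F .
\]
It follows that $\partial_tx=(xF/r_2)\,\mathcal E[x]$, where
\[
\mathcal E[x]=\a x(W_\phi+\a W^2)+\a W\tan\phi-1+x,\qquad W=\frac{x_\phi}{1+x}+\frac{1-x}x\tan\phi .
\]
At the poles $x=1$. At an interior maximum with $x>1$ we have $\mathcal E[x]\le x-1$. So the inequality $x\le1$ is preserved.

Let $\eta=(1-\a)/2$ and $0<\delta<\e$. Let $U$ be the even solution of $UU''=\eta$ with $U(0)=\delta$, on the interval $|\phi|\le\phi_1$ where $U\le2$. Then $U'^2=2\eta\log(U/\delta)$. Since $U'$ is concave for $\phi\ge0$, we have $\phi U'\le2U$ and $\phi^2\le2U^2/\eta$. In particular $\phi_1\to0$ as $\delta\to0$. Expanding $\mathcal E[U]$ and using these two bounds gives
\[
\mathcal E[U]\le-\eta+U\Big(C-\frac{\a(1-\a)}9U'^2\Big),
\]
where $C$ depends only on $\a$. The right side is negative where $U<\eta/C$. If $\delta$ is small it is also negative elsewhere, because $U'^2$ is large there.

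Take the prolate spheroid with $x=\frac\delta3+(1-\frac\delta3)\sin^2\phi$. For small $\delta$ it satisfies $x<U$ on $|\phi|\le\phi_1$. At $\pm\phi_1$ we have $x\le1<U$ for all times. By the maximum principle, $x<U$ for all $t<T$. On the equator this gives $\k_1/\k_2=x<\delta<\e$.
\end{proof}

\end{document}
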